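# Relative Continuity for Parallel Submodular Maximization: Logarithmic Adaptivity under Matroid and Down-Closed Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** The adaptivity of an algorithm is the number of sequential rounds in which it queries its objective. For maximizing a monotone submodular function on $n$ elements subject to a matroid, the known upper bound on adaptivity is $O(\log^2 n)$, while the lower bound is $\Omega(\log n/\log\log n)$. We close this gap up to the $\log\log n$ factor by obtaining the ratio $1-1/e-\varepsilon$ in $O(\varepsilon^{-1}\log n)$ rounds. For non-monotone functions we obtain the ratio $0.385$ in $O(\log n)$ rounds. To our knowledge, no ratio above $1/e$ was known with polylogarithmic adaptivity, even under a cardinality constraint. Both guarantees hold for the multilinear relaxation over any down-closed convex set containing the unit vectors. The method builds on Lu's relative continuity. In $O(\log n)$ rounds we learn a weighted entropy relative to which the objective is continuous, and we then run mirror ascent with this reference function.

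## 1 Introduction

An algorithm for maximizing a set function $f$ uses $r$ *rounds* if it makes its value queries in $r$ batches of polynomial size, each depending only on the answers to earlier batches. Balkanski and Singer [3] introduced this measure of parallelism. They proved that any constant-factor approximation of a monotone submodular function requires $\Omega(\log n/\log\log n)$ rounds, even under a cardinality constraint. For that constraint, the essentially optimal ratio $1-1/e-\varepsilon$ can be attained in $O(\varepsilon^{-2}\log n)$ rounds [1, 11, 14].

Less is known for other constraints. The central example is
$$\text{MAT:}\qquad \max\{f(S): S\in\mathcal I\},$$
where $\mathcal I$ is the family of independent sets of a matroid of rank $k$. For fixed $\varepsilon$, the best algorithms known to us take $O(\log n\log k)$ rounds [2, 8] or $O(\log^2 n)$ rounds [13]. They visit logarithmically many marginal values in turn and spend logarithmically many rounds on each. This leaves open whether $O(\log n)$ rounds suffice.

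A second question arises when $f$ is not monotone. Sequential algorithms reach the ratios $0.385$ [4] and $0.401$ [5]. Algorithms with polylogarithmic adaptivity have stopped at $1/e-\varepsilon$, both for matroids [13] and for a cardinality constraint [10, 12]. Is $1/e$ a barrier for them?

We answer both questions. For MAT, and for the multilinear relaxation over a general down-closed convex set, we obtain:

* the ratio $1-1/e-\varepsilon$ in $O(\varepsilon^{-1}\log n)$ rounds when $f$ is monotone;
* the ratio $0.385$ in $O(\log n)$ rounds for every nonnegative submodular $f$.

The difficulty is that the gradient of the relaxation can be $n$ times larger than the optimal value, so an analysis based on a Lipschitz constant gives polynomially many steps. Lu [18] treats non-Lipschitz convex problems by fitting a reference function to the growth of the gradients and measuring them against its Bregman distance. We follow this idea with a weighted entropy. Since the objective is a black box, the weights have to be learned, and our main construction learns them in $O(\log n)$ rounds. It uses very long mirror steps while the weights are poor and shorter steps as they improve. The lengths of its phases form a geometric series.

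Several other ingredients come from earlier work. Continuous greedy is due to Calinescu, Chekuri, Pál and Vondrák [6], and its measured form to Feldman, Naor and Schwartz [15]. Growing a solution multiplicatively and evaluating the gradient slightly ahead of it appear in parallel algorithms for packing constraints [7, 13]. No-regret choices inside a greedy method go back to Streeter and Golovin [19], and mirror ascent for continuous submodular functions was analyzed in [16]. The constant $0.385$ comes from the scheme of Buchbinder and Feldman [4], which guides the greedy method by a fractional local optimum in the sense of [9]. We show that the iterates of a short run of mirror ascent can replace that local optimum.

Section 2 recalls the multilinear relaxation. Section 3 sets up relative continuity. Section 4 proves guarantees when a suitable reference function is given. Section 5 constructs the reference function and derives the main theorems.

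**Notation.** The ground set is $N=\{1,\dots,n\}$ with $n\ge2$. We write $\mathbf 1$ for the all-ones vector and $\mathbf 1_S$ for the indicator of $S$. Inequalities, minima, maxima, quotients, exponentials and positive parts $x_+$ of vectors are coordinatewise. The coordinatewise product is $x\circ y$, and $x\oplus y:=x+y-x\circ y$. On $[0,1]^n$ the operation $\oplus$ is associative, commutative and nondecreasing in each argument. The notation $R\sim x$ means that $R$ contains each $i$ independently with probability $x_i$.

## 2 Traditional Continuous Greedy

Let $f:2^N\to\mathbb R_+$ be submodular, and let $F(x):=\mathbb E_{R\sim x}f(R)$ be its multilinear extension. We study
$$P:\qquad F^*:=\max\{F(x):x\in Q\}.\tag{1}$$
Here $Q\subseteq[0,1]^n$ is closed, convex and *down-closed*, meaning that $0\le x\le y\in Q$ implies $x\in Q$. We assume that $Q$ contains the unit vectors, so that $\frac1n\mathbf 1\in Q$. Let $x^*$ be an optimal solution and put
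$$\sigma(w):=\max_{u\in Q}\langle w,u\rangle .$$
The function $\sigma$ is monotone, subadditive and positively homogeneous, and $\sigma(\mathbf 1)\le n$. The set $Q$ is known to the algorithm, and only queries to $f$ are counted.

### 2.1 Exact Gradients

We have $\partial_iF(x)=\mathbb E_{R\sim x}[f(R\cup\{i\})-f(R\setminus\{i\})]$. Submodularity therefore gives, for $x\le y$,
$$\nabla F(y)\le\nabla F(x),\qquad \langle\nabla F(y),y-x\rangle\le F(y)-F(x)\le\langle\nabla F(x),y-x\rangle.\tag{2}$$
In particular, $F$ is concave along nonnegative directions. Since also $F\ge0$,
$$F(\lambda x)\ge\lambda F(x)\quad(0\le\lambda\le1),\qquad F(x\oplus y)\ge(1-\|x\|_\infty)F(y).\tag{3}$$
For the second inequality, note that $s\mapsto F(y+s\,x\circ(\mathbf 1-y))$ is concave and nonnegative on $[0,1/\|x\|_\infty]$. We also use the standard fact that $F$ dominates the Lovász extension [20]:
$$F(x)\ge\int_0^1 f(\{i:x_i>\lambda\})\,d\lambda.\tag{4}$$

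Continuous greedy repeatedly adds $\tau v$ to its current point $y$, where $v$ maximizes $\langle\nabla F(y),v\rangle$ over $Q$. Its traditional analysis takes $\tau=1/\mathrm{poly}(n)$ so that the gradient barely changes within a step. For example, if $f(S)=\min\{|S|,1\}$ and $Q=[0,1]^n$, then $F^*=1$ and $\sigma(\nabla F(0))=n$. A step with $\tau=1/n$ already changes the gradient by a constant factor.

### 2.2 Sampled Gradients

Fix $\varepsilon\in(0,\frac12]$. One round determines $f_{\max}:=\max\{f(\emptyset),f(\{1\}),\dots,f(\{n\})\}$. We have $f_{\max}\le F^*$, and $0\le f\le nf_{\max}$ by subadditivity. We may assume $f_{\max}>0$. Put
$$\delta:=\varepsilon f_{\max}/n,\qquad\text{so that}\qquad n\delta\le\varepsilon F^*.$$
A *gradient call* at $x$ returns a vector $\gamma(x)$ with
$$\gamma(x)\le\nabla F(x)\le\gamma(x)+\delta\mathbf 1.\tag{5}$$
To implement it, estimate each partial derivative within $\delta/2$ by sampling and subtract $\delta/2$. By Hoeffding's inequality, one round of $\mathrm{poly}(n,1/\varepsilon,\log(1/p))$ queries succeeds with probability $1-p$. Values of $F$ can be estimated within $\delta$ in the same way.

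We choose $p$ so that all estimates in a run succeed with probability at least $1-\varepsilon$. The analysis treats them as always correct, but otherwise arbitrary. This changes the expected value of the output by at most $\varepsilon F^*$. Indeed, the real run can be coupled with a run in which every failed estimate is replaced by the exact value, and both runs return points of $Q$.

## 3 Relative Continuity

For $w>0$, consider the reference function $h_w(x):=\sum_iw_i(x_i\ln x_i-x_i)$. Its Bregman distance is
$$D_w(y,x)=\sum_iw_i\Big(y_i\ln\frac{y_i}{x_i}-y_i+x_i\Big)\ge0\qquad(y\ge0,\ x>0).$$

**Definition 3.1.** A multilinear extension $\Phi$ is *$W$-relative continuous from above* with respect to $h_w$ on $Q$ if $\nabla\Phi(x)\le w$ for all $x\in[0,1]^n$ and $\sigma(w)\le W$.

No lower bound on the gradient is required. Let $\psi(s):=e^s-1-s$. We will use that $\psi(s)\le s^2$ for $|s|\le1$, and that $\psi(rs)\le r\psi(s)$ for $r\in[0,1]$ by convexity.

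**Proposition 3.1 (Key property).** For all $g\in\mathbb R^n$, $\eta>0$, $v>0$ and $y\ge0$,
$$\eta\langle g,y-v\rangle\le D_w(y,v)+\sum_iw_iv_i\,\psi(\eta g_i/w_i).\tag{6}$$
If $0\le g\le w$, the last sum is at most $\psi(\eta)\langle g,v\rangle$.

**Proof.** The function $y\mapsto\eta\langle g,y-v\rangle-D_w(y,v)$ is maximized at $y=v\circ\exp(\eta g/w)$, where it equals the last sum in (6). For the second claim, use $\psi(rs)\le r\psi(s)$ with $r=g_i/w_i$ and $s=\eta$. ∎

Suppose $\Phi$ is monotone and satisfies Definition 3.1, $v\in Q$, and $\eta\le1$. Then (6) gives $\langle\nabla\Phi(v),y-v\rangle\le\frac1\eta D_w(y,v)+\eta W$. This is the key property of [18, Proposition 3.1] for $-\Phi$, with $M^2=2W$. The form (6) has two further uses: it allows large $\eta$, and it bounds the error by the gain $\langle g,v\rangle$ itself. Both are needed in Section 5.

For $v\in Q$ with $v>0$, define the mirror step
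$$\mathrm{Step}_w(v,c):=\arg\max_{y\in Q}\{\langle c,y\rangle-D_w(y,v)\}.\tag{7}$$
The maximizer is unique. It is positive because $-y\ln y$ has infinite slope at $0$ and $Q$ contains the positive point $v$.

**Lemma 3.1.** Let $v^+=\mathrm{Step}_w(v,\eta g)$ and $u\in Q$. Then:

1. $v^+\le v\circ\exp(\eta g/w)$.
2. $\eta\langle g,u-v^+\rangle\le D_w(u,v)-D_w(u,v^+)$.
3. $\eta\langle g,u-v\rangle\le D_w(u,v)-D_w(u,v^+)+\sum_iw_iv_i\psi(\eta g_i/w_i)$.

**Proof.** The objective in (7) is separable, and its $i$th term is decreasing beyond $v_ie^{\eta g_i/w_i}$. If $v_i^+$ exceeded this value, lowering it would improve the objective without leaving $Q$. This proves part 1.

The first-order condition at $v^+$ gives the usual three-point inequality
$$\eta\langle g,u-v^+\rangle\le\langle\nabla h_w(v^+)-\nabla h_w(v),u-v^+\rangle=D_w(u,v)-D_w(u,v^+)-D_w(v^+,v).$$
Dropping the last term gives part 2. Adding (6) with $y=v^+$ gives part 3. ∎

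Finally, since $u\le\mathbf 1$ and $\frac1n\mathbf 1\in Q$, every $u\in Q$ and $\rho\in(0,1]$ satisfy
$$D_w\big(u,\tfrac\rho n\mathbf 1\big)\le\langle w,u\rangle\ln(n/\rho)+\rho\,\sigma(w).\tag{8}$$

## 4 Computational Analysis for Mirror Greedy and Mirror Local Search

Throughout this section, $\Phi$ is the multilinear extension of a nonnegative submodular function $\phi$, and it is $W$-relative continuous from above with respect to $h_w$. The symbol $\gamma$ denotes gradient calls for $\Phi$ satisfying (5), so $\gamma\le w$. We fix an arbitrary comparison point $u\in Q$. Facts (2)–(4) apply to $\Phi$.

Our first algorithm replaces the linear maximization in measured continuous greedy by one mirror step. The direction can then grow by at most a factor $e$ per step, so we can query a point that dominates the next iterate before that iterate is chosen.

> **Algorithm 1: Mirror Greedy**
>
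> **Initialize.** Given $T\ge3$ and sets $A_1,\dots,A_T\subseteq N$, put $\tau=1/T$, $y^0=0$ and $v^0=\frac1n\mathbf 1$.
>
> **Perform updates.** For $k=1,\dots,T$, with $\eta_k=(1-\tau)^{T-k}$:
> $$q^k=y^{k-1}\oplus3\tau v^{k-1},\qquad g^k=\mathbf 1_{A_k}\circ(\mathbf 1-y^{k-1})\circ\gamma(q^k)_+,$$
> $$v^k=\mathrm{Step}_w(v^{k-1},\eta_kg^k),\qquad y^k=y^{k-1}\oplus\big(\tau v^k\circ\mathbf 1_{\{i:\,g_i^k>0\}}\big).$$

**Theorem 4.1 (Bound for Mirror Greedy).** Algorithm 1 uses $T$ rounds, and $y^T\in Q$. With $H_k:=\Phi\big(y^{k-1}\oplus(u\circ\mathbf 1_{A_k})\big)$,
$$\Phi(y^T)\ge\tfrac14\Phi(0)+(1-3\tau)\,\tau\sum_{k=1}^T\eta_kH_k-\tau W(\ln n+4)-n\delta.\tag{9}$$

**Proof.** We have $y^T\le\tau\sum_kv^k\in Q$, so $y^T\in Q$. Since $0\le g^k\le w$ and $\eta_k\le1$, Lemma 3.1(1) gives $v^k\le3v^{k-1}$. Hence $y^{k-1}\le y^k\le q^k$. By (2) and (5),
$$\Phi(y^k)-\Phi(y^{k-1})\ge\langle\nabla\Phi(q^k),y^k-y^{k-1}\rangle\ge\tau\langle g^k,v^k\rangle.\tag{10}$$

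Put $u^k=u\circ\mathbf 1_{A_k}$. Using (2), (5) and $\mathbf 1-q^k\le\mathbf 1-y^{k-1}$, we get
$$\Phi(q^k\oplus u^k)-\Phi(q^k)\le\langle\nabla\Phi(q^k),(\mathbf 1-q^k)\circ u^k\rangle\le\langle g^k,u\rangle+n\delta .$$
By (3), $\Phi(q^k\oplus u^k)\ge(1-3\tau)H_k$. By (2) and Definition 3.1,
$$\Phi(q^k)\le\Phi(y^{k-1})+3\tau\langle w,v^{k-1}\rangle\le\Phi(y^{k-1})+3\tau W.$$
Combining these three inequalities with (10) yields
$$\Phi(y^k)\ge(1-\tau)\Phi(y^{k-1})+\tau\Big[(1-3\tau)H_k-3\tau W-n\delta-\langle g^k,u-v^k\rangle\Big].$$
Multiply by $\eta_k$ and sum over $k$. The values of $\Phi$ telescope, and we have $(1-\tau)^T\ge\frac14$ and $\tau\sum_k\eta_k\le1$. Finally, Lemma 3.1(2) and (8) give
$$\sum_k\eta_k\langle g^k,u-v^k\rangle\le D_w(u,v^0)\le W(\ln n+1).$$
This proves (9). ∎

**Corollary 4.1.** If $\phi$ is monotone and every $A_k$ equals $N$, then
$$\Phi(y^T)\ge\tfrac14\Phi(0)+(1-3\tau)(1-1/e)\Phi(u)-\tau W(\ln n+4)-n\delta .$$

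**Proof.** We have $H_k\ge\Phi(u)$ and $\tau\sum_k\eta_k=1-(1-\tau)^T\ge1-1/e$. ∎

For non-monotone functions we also need a substitute for a local optimum. In the rest of this section, let $U$ satisfy
$$\max_Q\Phi\le U,\qquad W\le cU/\varepsilon,\qquad n\delta\le\varepsilon U.\tag{11}$$
Constants in $O(\cdot)$ depend only on $c$. The algorithms do not need to know $U$ or $W$.

> **Algorithm 2: Mirror Local Search**
>
> **Initialize.** Put $\kappa=\varepsilon^{-2}$, $\eta=\varepsilon^6$, $T'=\lceil\varepsilon^{-8}(\ln n+1)\rceil$ and $z^1=\frac1n\mathbf 1$.
>
> **Perform updates.** For $j=1,\dots,T'$, make one gradient call at $z^j$ and set
> $$g^j=\max\{\gamma(z^j),-\kappa w\},\qquad S_j=\{i:\gamma_i(z^j)<-\kappa w_i\},$$
> $$\hat z^j=z^j\circ\mathbf 1_{N\setminus S_j},\qquad z^{j+1}=\mathrm{Step}_w(z^j,\eta g^j).$$

Write $\mathbb E_j$ for the average over $j=1,\dots,T'$, and define
$$V:=\max_j\max\{\Phi(z^j),\Phi(\hat z^j)\},\qquad\alpha:=\mathbb E_j\Phi(z^j\circ u),\qquad\beta:=\mathbb E_j\Phi(z^j\oplus u).$$

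**Theorem 4.2 (Bound for Mirror Local Search).** Under (11),
$$\alpha\le V+O(\varepsilon)U,\qquad\alpha+\beta\le2V+O(\varepsilon)U.$$

**Proof.** Since $|g^j|\le\kappa w$ and $\eta\kappa\le1$, we have $\sum_iw_iz_i^j\psi(\eta g_i^j/w_i)\le\eta^2\kappa^2W$. Put
$$\xi:=W\Big(\frac{\ln n+1}{\eta T'}+\eta\kappa^2\Big)\le2\varepsilon^2W=O(\varepsilon)U.$$
Summing Lemma 3.1(3) and using (8) gives
$$\mathbb E_j\langle g^j,u-z^j\rangle\le\xi.\tag{12}$$
Lemma 3.1(1) implies $w_i(z_i^{j+1}-z_i^j)\le\eta g_i^jz_i^j+w_iz_i^j\psi(\eta g_i^j/w_i)$. Multiply by $p_i\in[0,1]$ and sum over $i$ and $j$. The left side sums to at least $-\langle w,z^1\rangle\ge-W$, so
$$-\mathbb E_j\langle g^j,p\circ z^j\rangle\le\xi\qquad\text{for every }p\in[0,1]^n.\tag{13}$$

Let $r_j:=\langle w,z^j\circ\mathbf 1_{S_j}\rangle$. Then $\langle g^j,z^j\rangle\le W-\kappa r_j$. Taking $p=\mathbf 1$ in (13) gives
$$\mathbb E_jr_j\le(W+\xi)/\kappa=O(\varepsilon)U.\tag{14}$$

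Now fix $j$ and omit it from the notation. By (2) and $\nabla\Phi(z)\le g+\delta\mathbf 1$,
$$\Phi(z\oplus u)\le\Phi(z)+\langle g,u\circ(\mathbf 1-z)\rangle+n\delta.\tag{15}$$
By (2) and $\nabla\Phi\le w$, we have $\Phi(z\circ u)\le\Phi(\hat z\circ u)+r$. On the support of $\hat z$ we have $\nabla\Phi(\hat z)\ge\nabla\Phi(z)\ge g$, while $g<0$ on $S$. Applying (2) to $\hat z\circ u\le\hat z$ therefore gives
$$\Phi(z\circ u)\le\Phi(\hat z)-\langle g,\hat z\circ(\mathbf 1-u)\rangle+r\le\Phi(\hat z)-\langle g,z\circ(\mathbf 1-u)\rangle+r.\tag{16}$$

Average (16), and use (14) and (13) with $p=\mathbf 1-u$. This proves the first claim. For the second, add (15) and (16). Their inner products combine to $\langle g,u-z\rangle$, so (12) and (14) finish the proof. ∎

The next theorem combines the two algorithms. Its calculation is that of [4], and we include it for completeness.

**Theorem 4.3 (Bound for non-monotone functions).** Assume (11) and run Algorithm 2. Choose $j$ uniformly from $\{1,\dots,T'\}$ and draw $Z\sim z^j$. Then run Algorithm 1 with $T=8\lceil\varepsilon^{-2}(\ln n+4)\rceil$, taking $A_k=N\setminus Z$ for $k\le K:=3T/8$ and $A_k=N$ for $k>K$. We have
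$$\mathbb E\max\{V,\Phi(y^T)\}\ge0.3856\,\Phi(u)-O(\varepsilon)U.$$

**Proof.** Condition on the run of Algorithm 2, and draw $O\sim u$ independently of everything else. By multilinearity and (4),
$$H_k\ge\mathbb E_O\int_0^1\phi\big((O\cap A_k)\cup Y_\lambda\big)\,d\lambda,\qquad Y_\lambda:=\{i:y_i^{k-1}>\lambda\}.$$
Suppose $Y\cap Z=\emptyset$ and $O'$ is either $O$ or $O\setminus Z$. Then $(O'\cup Y)\cap(O\cup Z)=O'$. Submodularity and nonnegativity give
$$\phi(O'\cup Y)\ge\phi(O')-\phi(O\cup Z),\qquad\phi(O\setminus Z)\ge\phi(O)-\phi(O\cap Z).\tag{17}$$

Put $b_k=(1-\tau)^{k-1}$ and $d_k=(1-\tau)^{k-1-K}$. The update of $y$ has the following consequences.

* $Y_\lambda=\emptyset$ whenever $\lambda\ge1-b_k$.
* If $k\le K$, then $Y_\lambda\cap Z=\emptyset$ for every $\lambda$.
* If $k>K$, then $Y_\lambda\cap Z=\emptyset$ whenever $\lambda\ge1-d_k$.

Apply (17) on these ranges and $\phi\ge0$ elsewhere. Since $\mathbb E\phi(O\cap Z)=\alpha$ and $\mathbb E\phi(O\cup Z)=\beta$, we obtain
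$$\mathbb EH_k\ge\begin{cases}\Phi(u)-\alpha-(1-b_k)\beta,&k\le K,\\ d_k\Phi(u)-(d_k-b_k)\beta,&k>K.\end{cases}$$

The quantities $\Phi(u)$, $\alpha$ and $\beta$ are all $O(U)$, by (11) and Theorem 4.2. Let $s=3/8$ and $t=k\tau$. Up to errors $O(\tau)$, we have $\eta_k=e^{t-1}$, $b_k=e^{-t}$ and $d_k=e^{s-t}$. Also $\tau W(\ln n+4)=O(\varepsilon)U$. Thus (9) gives
$$\begin{aligned}\mathbb E\Phi(y^T)\ge{}&\int_0^se^{t-1}\big[\Phi(u)-\alpha-(1-e^{-t})\beta\big]dt\\&+\int_s^1e^{t-1}\big[e^{s-t}\Phi(u)-(e^{s-t}-e^{-t})\beta\big]dt-O(\varepsilon)U\\={}&e^{-1}\big[(1+c_2)\Phi(u)-c_1\alpha-c_2\beta\big]-O(\varepsilon)U,\end{aligned}$$
where $c_1=e^s-1=0.45499\ldots$ and $c_2=(2-s)e^s-2=0.36436\ldots$.

Since $c_1\ge c_2\ge0$, Theorem 4.2 implies
$$c_1\alpha+c_2\beta=c_2(\alpha+\beta)+(c_1-c_2)\alpha\le(c_1+c_2)V+O(\varepsilon)U.$$
Therefore
$$(e+c_1+c_2)\,\mathbb E\max\{V,\Phi(y^T)\}\ge(1+c_2)\Phi(u)-O(\varepsilon)U.$$
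The claim follows from $(1+c_2)/(e+c_1+c_2)>0.3856$. ∎

## 5 Specifying a Reference Function with Relative Continuity

We return to the function $F$ of problem (1). To apply Section 4, we need an upper bound $w$ on the gradient with $\sigma(w)=O(F^*/\varepsilon)$. The example in Section 2.1 shows that there may be none on the whole cube. We will find a point $a\in\varepsilon Q$ and a bound of this kind that is valid above $a$.

### 5.1 Learning the Weights

Each phase of the following algorithm has a parameter $\Lambda$. It clips the gradient at $w/\Lambda$ and runs mirror ascent with step-size $\ln\Lambda$. Consider a coordinate whose partial derivative stays above the clipping level. Its gain is then equal to its weight in the reference function at every step. On such coordinates, $O(1+\log n/\log\Lambda)$ steps suffice for the total gain to exceed the initial Bregman distance. All other coordinates end the phase with their weights reduced by a factor $\Lambda$, up to sampling error.

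Let $\Lambda_j:=\exp\big(3(10/9)^j\big)$, and let $J\ge0$ be the least integer with $\Lambda_J^5\ge2n$.

> **Algorithm 3: Learning the Reference Function**
>
> **Initialize.** Put $a=0$ and $w=\gamma(0)_++\delta\mathbf 1$.
>
> **For** $j=J,J-1,\dots,0$:
>
> 1. Put $\Lambda=\Lambda_j$, $\eta=\ln\Lambda$, $B=\lceil2\ln(n\Lambda)/\eta\rceil$, $\tau=\varepsilon/(\Lambda B)$, $x^0=a$ and $v^0=\frac1{n\Lambda}\mathbf 1$.
> 2. For $k=1,\dots,B$, set
> $$x^k=x^{k-1}+\tau v^{k-1},\qquad g^k=\min\{\gamma(x^k)_+,\,w/\Lambda\},\qquad v^k=\mathrm{Step}_{w/\Lambda}(v^{k-1},\eta g^k).$$
> 3. Replace $a$ by $x^B$ and $w$ by $\gamma(x^B)_++\delta\mathbf 1$.

**Theorem 5.1.** Algorithm 3 uses $O(\log n)$ rounds. It returns $a\in\varepsilon Q$ and $w>0$ with $\nabla F(a)\le w$ and
$$\sigma(w)\le C_0\Big(F^*+\frac{\bar F(a)}\varepsilon\Big),\qquad\text{where }\bar F(a):=\max_{0\le x\le a}F(x)\text{ and }C_0:=3e^{12}.$$

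**Proof.** *Rounds and feasibility.* Phase $j$ takes at most $3+\frac23(9/10)^j\ln n$ rounds, and $J=O(1+\log\log n)$. The total is therefore $O(\log n)$.

Phase $j$ adds an element of $(\varepsilon/\Lambda_j)Q$ to $a$. Since $\Lambda_j\ge e^{3+j/3}$, we have $\sum_j1/\Lambda_j\le1$. Hence every $x^k$ lies in $\varepsilon Q$. By (5), at the start and end of each phase,
$$w>0,\qquad\nabla F(a)\le w\le\nabla F(a)_++\delta\mathbf 1 .$$

*The gain of a phase.* Let $a^{\rm out}$ be the final output, and put $\Gamma:=F^*+\bar F(a^{\rm out})/\varepsilon$. Fix a phase that starts from $(a,w)$ and ends with $(a',w')$. Define
$$G:=\tau\sum_{k=1}^B\langle g^k,v^{k-1}\rangle .$$
Consider the auxiliary path $\hat x^0=a$, $\hat x^k=\hat x^{k-1}+\tau v^{k-1}\circ\mathbf 1_{\{i:\,g_i^k>0\}}$. It satisfies $\hat x^k\le x^k$. Whenever $g_i^k>0$, we therefore have $\partial_iF(\hat x^k)\ge\partial_iF(x^k)\ge g_i^k$. By (2),
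$$G\le F(\hat x^B)-F(a)\le\bar F(a^{\rm out}).\tag{18}$$

*The coordinates that remain large.* Let $S:=\{i:\partial_iF(x^B)\ge w_i/\Lambda+\delta\}$. Since $x^k\le x^B$, (2) and (5) show that $g_i^k=w_i/\Lambda$ for all $i\in S$ and all $k$.

Let $u\in Q$ be supported on $S$, so that $\langle g^k,u\rangle=\langle w,u\rangle/\Lambda$. Apply Lemma 3.1(3) and the last statement of Proposition 3.1, both with weights $w/\Lambda$. Since $\eta+\psi(\eta)\le\Lambda$, we get
$$\frac\eta\Lambda\langle w,u\rangle\le\Lambda\langle g^k,v^{k-1}\rangle+\frac1\Lambda\big[D_w(u,v^{k-1})-D_w(u,v^k)\big].$$
Sum over $k$, multiply by $\Lambda$, and use (8) with $\rho=1/\Lambda$:
$$\eta B\langle w,u\rangle\le\frac{\Lambda^3BG}\varepsilon+\langle w,u\rangle\ln(n\Lambda)+\frac{\sigma(w)}\Lambda .$$
We have $\ln(n\Lambda)\le\eta B/2$ and $\eta B/2\ge B\ge1$. Hence $\langle w,u\rangle\le\Lambda^3G/\varepsilon+\sigma(w)/\Lambda$. As $Q$ is down-closed, this means
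$$\sigma(w\circ\mathbf 1_S)\le\Lambda^3G/\varepsilon+\sigma(w)/\Lambda.\tag{19}$$

*The new weights.* If $i\notin S$, then $w_i'\le w_i/\Lambda+2\delta$. If $i\in S$, then $w_i'\le\partial_iF(a)_++\delta\le w_i+\delta$. Thus
$$w'\le w/\Lambda+w\circ\mathbf 1_S+2\delta\mathbf 1 .$$
Using (18), (19) and $n\delta\le F^*$, we conclude that
$$\sigma(w')\le\frac{2\sigma(w)}\Lambda+\frac{\Lambda^3G}\varepsilon+2F^*\le\frac{2\sigma(w)}\Lambda+\Lambda^3\Gamma.\tag{20}$$

*Induction.* We claim that $\sigma(w)\le\Lambda_j^5\Gamma$ at the start of phase $j$. For $j=J$, the initial weights are at most $2f_{\max}$, so $\sigma(w)\le2nF^*\le\Lambda_J^5\Gamma$.

If the claim holds for $j$, then (20) gives $\sigma(w')\le3\Lambda_j^4\Gamma$. For $j\ge1$ this is at most $\Lambda_j^{9/2}\Gamma=\Lambda_{j-1}^5\Gamma$, because $\Lambda_j\ge9$. For $j=0$ it equals $C_0\Gamma$. ∎

### 5.2 The Shifted Objective

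Given the output of Algorithm 3, define
$$\pi(y):=a\oplus(1-\varepsilon)y,\qquad\Phi(y):=F(\pi(y)).$$

**Proposition 5.1.** The function $\Phi$ is the multilinear extension of a nonnegative submodular function, which is monotone if $f$ is. Moreover:

1. $\Phi$ is $\sigma(w)$-relative continuous from above with respect to $h_w$.
2. $\pi(Q)\subseteq Q$, $\Phi(0)=F(a)$ and $\Phi(x^*)\ge(1-\varepsilon)^2F^*$.
3. A gradient call for $\Phi$ requires one gradient call for $F$.

**Proof.** Each coordinate $\pi_i(y)$ is a nondecreasing affine function of $y_i$. Hence $\Phi$ is nonnegative and multilinear, with
$$\partial_i\Phi(y)=(1-\varepsilon)(1-a_i)\,\partial_iF(\pi(y)).$$
These derivatives are nonincreasing in $y$, so the restriction of $\Phi$ to $\{0,1\}^n$ is submodular. They are nonnegative if $f$ is monotone.

The factor $(1-\varepsilon)(1-a_i)$ lies in $[0,1]$, which gives part 3. Since $\pi(y)\ge a$, we have $\nabla F(\pi(y))\le\nabla F(a)\le w$, and part 1 follows because $w>0$.

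For part 2, if $y\in Q$ then $\pi(y)\le a+(1-\varepsilon)y\in Q$. Also $\pi(0)=a$. The last inequality follows from (3) and $\|a\|_\infty\le\varepsilon$. ∎

### 5.3 Guarantees for Down-Closed Sets and for MAT

**Theorem 5.2 (Monotone functions).** Let $f$ be monotone and $\varepsilon\in(0,\frac12]$. There is a randomized algorithm that uses $O(\varepsilon^{-1}\log n)$ rounds and $\mathrm{poly}(n,1/\varepsilon)$ queries, and returns $x\in Q$ with
$$\mathbb EF(x)\ge(1-1/e-\varepsilon)F^* .$$

**Proof.** Run Algorithm 3. Then run Algorithm 1 on $\Phi$ with every $A_k=N$ and $T=\lceil4C_0(\ln n+4)/\varepsilon\rceil$. Return $x=\pi(y^T)$.

Monotonicity gives $\bar F(a)=F(a)=\Phi(0)$. By Theorem 5.1,
$$\tau\,\sigma(w)(\ln n+4)\le\tfrac\varepsilon4F^*+\tfrac14\Phi(0).$$
The last term is cancelled by the first term in Corollary 4.1. Taking $u=x^*$ there and using $3\tau\le\varepsilon$, we obtain
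$$F(x)\ge(1-1/e)(1-\varepsilon)^3F^*-\tfrac54\varepsilon F^*\ge(1-1/e-4\varepsilon)F^* .$$
Failed estimates cost a further $\varepsilon F^*$ in expectation. Running the algorithm with $\varepsilon/5$ completes the proof. ∎

**Theorem 5.3 (Non-monotone functions).** Let $f$ be nonnegative and submodular. There is a randomized algorithm that uses $O(\log n)$ rounds and $\mathrm{poly}(n)$ queries, and returns $x\in Q$ with
$$\mathbb EF(x)\ge0.385\,F^* .$$

**Proof.** Run Algorithm 3. Since $\bar F(a)\le F^*$, Theorem 5.1 and Proposition 5.1 show that (11) holds with $U=F^*$ and $c=2C_0$.

Run the procedure of Theorem 4.3 on $\Phi$. In one more round, estimate $\Phi$ at $y^T$ and at all the points $z^j$ and $\hat z^j$. Return the image under $\pi$ of the point with the largest estimate. Taking $u=x^*$ gives
$$\mathbb EF(x)\ge\big(0.3856-O(\varepsilon)\big)F^*$$
after $O(\varepsilon^{-8}\log n)$ rounds. It remains to fix $\varepsilon$ to be a sufficiently small absolute constant. ∎

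**Matroids.** Delete the loops of the matroid and let $Q$ be the convex hull of the indicators of its independent sets. Then $Q$ meets our assumptions, and $F^*\ge\max_{S\in\mathcal I}f(S)$.

We use the following form of randomized pipage rounding [6, 20]. Given $x\in Q$, it returns a random $S\in\mathcal I$ such that $\mathbb Ef(S)\ge F(x)$ for every submodular $f$, and it makes no queries to $f$. This gives the results announced in the introduction.

**Corollary 5.1.** For MAT, the expected approximation ratio $1-1/e-\varepsilon$ is attainable in $O(\varepsilon^{-1}\log n)$ rounds when $f$ is monotone. The expected ratio $0.385$ is attainable in $O(\log n)$ rounds for every nonnegative submodular $f$.

**Remark 5.1 (Comparison in the monotone case).** For matroids, Corollary 5.1 improves the $O(\varepsilon^{-3}\log^2n)$ bound of [13] in both parameters, and removes the factor $\log k$ from [2, 8]. It also improves the dependence on $\varepsilon$ in the bounds of [1, 11, 14] for a cardinality constraint. For fractional packing with $m$ constraints and feasible singletons, [13] uses $O(\varepsilon^{-2}\log(n/\varepsilon)\log(1/\varepsilon)\log(n+m))$ rounds. The bound of Theorem 5.2 does not depend on $m$.

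The dependence on $n$ is optimal up to a factor $\log\log n$, by [3]. We do not prove that the dependence on $\varepsilon$ is optimal. Li, Liu and Vondrák [17] show that, already under a cardinality constraint, $r$ rounds must lose $\Omega(\min\{1/r,\log^2n/r^3\})$ against $1-1/e$ for $r$ up to a fixed power of $n$. Our algorithm loses $O(\log n/r)$.

**Remark 5.2 (Comparison in the non-monotone case).** Theorem 5.3 raises the ratio $1/e-\varepsilon$ of [10, 12, 13] to $0.385$. For matroids it also lowers the number of rounds from $O(\log^2n)$ to $O(\log n)$. It does not reach the sequential ratio $0.401$ of [5].

**Remark 5.3 (Solving the subproblem).** The step (7) maximizes a separable concave function over $Q$ and makes no queries. Our theorems assume that it is solved exactly, as the adaptivity model permits. If $Q$ has a polynomial-time separation oracle, as matroid polytopes do, a polynomial-time approximation suffices.

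To see this, note that the objective is strongly concave with modulus $\min_iw_i$. For $\zeta\le\frac12$, the ellipsoid method finds $\tilde v\in Q$ with $\|\tilde v-v^+\|_\infty\le\zeta/n$. Replace $v^+$ by
$$\min\Big\{(1-\zeta)\tilde v+\tfrac\zeta n\mathbf 1,\ v\circ\exp(\eta g/w)\Big\}.$$
This point lies in $Q$, satisfies Lemma 3.1(1), and lies between $(1-\zeta)v^+$ and $v^++2\zeta\mathbf 1$. Parts 2 and 3 of the lemma, as we use them, then hold with an additive error $O(\zeta\|w\|_1)$. Since $\|w\|_1\le2nF^*$, it is enough to take $\zeta=1/\mathrm{poly}(n,1/\varepsilon)$. We claim no bound on the parallel depth of this computation, and we have not tried to minimize the total number of queries.
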